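\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\makeatletter
\renewcommand{\paragraph}{\@startsection{paragraph}{4}{\z@}{.5\baselineskip}{-\fontdimen2\font}{\bfseries}}
\makeatother

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb C}\newcommand{\bE}{\mathbb E}\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}\newcommand{\bH}{\mathbb H}\newcommand{\bK}{\mathbb K}
\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
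\newcommand{\cB}{\mathcal B}\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\fo}{\mathfrak o}
\newcommand{\Fp}{\overline{\bF}_p}\newcommand{\Qb}{\overline{\bQ}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\per}{per}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Rel}{Rel}

\title{Integral Models of Affine Invariant Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an affine invariant manifold has a smooth model with nonempty fibers away from an explicit finite set of primes, and that its field of definition is unramified outside this set.
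The primes are read off from the real multiplication and the torsion relations on the manifold.
Teichm\"uller curves, together with their cusps, have good reduction at all other primes.
For the Weierstrass curves in genus two, this proves for every nonsquare discriminant a pattern that Kumar and Mukamel found in examples.
\end{abstract}

\maketitle

\section{Introduction}

Fix $g\ge2$ and positive integers $\kappa=(m_1,\dots,m_n)$ with sum $2g-2$.
The stratum $\cH=\cH(\kappa)$ classifies smooth curves $X$ of genus $g$ with a $1$-form $\omega$ whose divisor is $\sum m_iz_i$, for distinct points $z_i$.
This definition makes sense over any ring.
Over $\bC$, the periods of $\omega$ are local coordinates and $\mathrm{GL}_2^+\bR$ acts.
By the work of Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}, the orbit closures are the \emph{affine invariant manifolds}, which are cut out locally by real linear equations in the periods.

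Filip \cite{Fil} proved that an affine invariant manifold $\cM$ is an algebraic variety defined over $\Qb$.
It can therefore be reduced modulo primes, and for formal reasons almost all reductions are smooth and nonempty.
This does not say which primes are exceptional, or which number field is needed.
In this paper we control the exceptional primes and the ramification of that field.

We attach to $\cM$ an explicit integer $N(\cM)$ (Definition~\ref{def:N}).
It is built from the real multiplication on $\cM$, which has a discriminant $\Delta$, and from a torsion order $\tau$.
If $\cM$ has rank $r$ and its linear equations have field of definition $k$, then every prime factor $p$ of $N(\cM)$ satisfies
\begin{equation}\label{eq:bound}
p\mid\tau\qquad\text{or}\qquad p\le\max\bigl(2g-1,\;r^{[k:\bQ]}\Delta\bigr).
\end{equation}

\begin{theorem}\label{thm:main}
Let $\cM\subseteq\cH$ be an affine invariant manifold, let $K$ be its field of definition as an algebraic subvariety, and let $N=N(\cM)$.
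\begin{enumerate}
\item[(i)] The number field $K$ is unramified at every prime not dividing $N$.
\item[(ii)] The normalization of the Zariski closure of $\cM$ in the stratum over $\cO_K[1/N]$ is smooth over $\cO_K[1/N]$, and all of its fibers are nonempty.
Its map to the stratum is unramified.
\end{enumerate}
\end{theorem}

For Teichm\"uller curves we also control the compactification.
Let $W$ be the ring of Witt vectors of $\Fp$.

\begin{theorem}\label{thm:curves}
Let $\cM$ be a closed $\mathrm{GL}_2^+\bR$-orbit and let $\overline C$ be the smooth projective model of the associated Teichm\"uller curve.
At every place above a prime $p\nmid N(\cM)$, the curve $\overline C$ has a smooth projective model over $W$ in which the cusps are disjoint sections.

The same holds after adding a level $\ell$ structure, for a prime $\ell\ne2,p$.
On that model the universal family extends to a stable pointed curve which is smooth away from the cusps.
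\end{theorem}

The Weierstrass curve $W_D$, which goes back to Calta \cite{Cal} and McMullen \cite{McM}, parametrizes genus two eigenforms with a double zero for the real quadratic order of discriminant $D$.

\begin{corollary}\label{cor:WD}
For every nonsquare discriminant $D$, each component of $\overline W_D$, together with its cusps, has good reduction in the sense of Theorem~\ref{thm:curves} at all primes not dividing
\[
N(D)=2D\prod_{\substack{0<e<\sqrt D\\ e\equiv D\bmod 2}}\frac{D-e^2}{4}.
\]
\end{corollary}

The integer $N(D)$ was introduced by Kumar and Mukamel \cite{KuM}.
From explicit equations they showed that the bad primes of $\overline W_D$ divide $N(D)$ for $D=21,44,53,56,60,61$, and they proved an analogous statement about the cusps of several curves of genus zero.
Earlier, Bouw and M\"oller \cite{BM} had proved good reduction outside explicit sets for $D=13,17$, also from equations, and had asked for a geometric proof.
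In recent work on Picard--Fuchs equations \cite{Bog}, the set of bad primes of a general such curve is left undetermined.

For covers of curves, statements like Theorem~\ref{thm:main} go back to Grothendieck, Fulton \cite{Ful} and Beckmann \cite{Bec}: primes larger than the degree are good.
This applies to square-tiled surfaces, and there $N(\cM)$ gives back the same bound (Example~\ref{ex:origami}).
In general there is no covering map to work with.
Our starting point is instead the pair of theorems on real multiplication and torsion, due to M\"oller \cite{MoV,MoT} for Teichm\"uller curves and to Filip \cite{FilS,Fil} in general.

\begin{remark}
\leavevmode
\begin{enumerate}
\item[(i)] Smoothness is the easier half of Theorem~\ref{thm:main}.
The difficulty is that the stratum is not proper, so all of $\cM$ could reduce into the boundary.
Part (i) depends on excluding this.
\item[(ii)] We do not claim that every prime dividing $N(\cM)$ is bad.
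Beyond Teichm\"uller curves, we do not claim that the fibers are connected.
\end{enumerate}
\end{remark}

\paragraph{Outline of the paper.}
Section~\ref{sec:N} defines $N(\cM)$ and computes two examples.

Section~\ref{sec:smooth} proves smoothness.
It carries Filip's local comparison of $\cM$ with a locus of real multiplication and torsion over to characteristic $p$, using the deformation-theoretic form of period coordinates (compare \cite{MoL}).

Section~\ref{sec:boundary} is the core of the paper.
It shows that a certain intersection number vanishes on every component of the special fiber that lies in the boundary.

Section~\ref{sec:conclusion} shows that this number is nonzero in characteristic zero, and deduces the results above.

\paragraph{Conventions.}
Moduli spaces are Deligne--Mumford stacks, and the zeros are labeled.
Forgetting the labels can only make the field of definition smaller.
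Since $\cM$ may cross itself, families over $\cM$ are understood to live on its normalization, which is smooth and connected.
We write $\bP\cH$ and $\bP\cM$ for the quotients by scaling.

\section{The primes attached to an affine manifold}\label{sec:N}

This section recalls what we need in characteristic zero and defines $N(\cM)$.

\paragraph{Real multiplication.}
The tangent space $T\cM$ lies in $H^1(X,\{z_i\};\bC)$.
Its image in absolute cohomology has dimension $2r$, where $r$ is the rank.
The kernel $\Rel(\cM)$ of this projection has some dimension $\rho$, so $\dim\cM=2r+\rho$.
By Wright \cite{Wri}, these spaces are defined over a number field $k\subset\bR$.

By \cite[Theorem 7.3]{FilS}, the field $k$ is totally real and acts by real multiplication on a factor of the Jacobian $J$.
Clearing denominators gives a Rosati-symmetric endomorphism $\theta$ of $J$ over $\cM$ with the following property: the image of $T\cM$ in $H^1$ is the eigenspace of $\theta$ for an eigenvalue $\lambda$, and $k=\bQ(\lambda)$.
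This eigenspace has Hodge numbers $(r,r)$.
Fix any such $\theta$.

Let $\chi\in\bZ[x]$ be the minimal polynomial of $\theta$.
It is separable, since $\theta$ is symmetric.
Write $\chi=\mu\chi_1$, where $\mu$ is the minimal polynomial of $\lambda$, and set
\[
\fo=\bZ[\lambda],\qquad \delta=\chi'(\lambda)=\mu'(\lambda)\chi_1(\lambda),\qquad \Delta=|\Nm_{k/\bQ}\delta|,
\]
\[
h(x)=\frac{\chi(x)}{x-\lambda}\in\fo[x],\qquad \Pi=\frac{h(\theta)}{\delta},\qquad q=\chi_1(\theta).
\]
The element $\Pi\in\End(J)\otimes\fo[1/\Delta]$ is the projector to the $\lambda$-eigenspace.
The ring $\fo$ acts on the abelian subvariety $q(J)$, with $\lambda$ acting as $\theta$.

\paragraph{Torsion.}
Let $L$ be the group of formal sums of $z_1,\dots,z_n$ of degree zero, and let $L_\fo=L\otimes\fo$.
Define
\[
\nu\colon L_\fo\to q(J),\qquad (z_i-z_{i'})\otimes f(\lambda)\mapsto f(\theta)\,q\,[z_i-z_{i'}].
\]
Filip's torsion theorem \cite{Fil} says that $\nu$ takes torsion values on the annihilator of $\Rel(\cM)$ in $L_\fo$.
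Let $\cR$ be the kernel of $\nu$ on this annihilator.
It has finite index there, so $L_\fo/\cR$ has rank $\rho$ over $\fo$.

For a partition $\sigma$ of $\{z_1,\dots,z_n\}$, let $L_\sigma\subseteq L_\fo$ be the submodule generated by the differences of points in the same block.

\begin{definition}\label{def:N}
Let $\tau$ be the least positive integer that kills the torsion of $L_\fo/(\cR+L_\sigma)$ for every $\sigma$.
Let
\[
\cB=\{\beta\in\fo:\ 0<\iota(\beta/\delta)\le r\ \text{ for every embedding }\iota\colon k\to\bR\}.
\]
We set
\[
N(\cM)=(2g-1)!\cdot\tau\cdot\prod_{\beta\in\cB}|\Nm_{k/\bQ}\beta|.
\]
\end{definition}

The set $\cB$ is finite and contains $\delta$, so $\Delta$ divides $N(\cM)$.
Its elements have norm at most $r^{[k:\bQ]}\Delta$ in absolute value, which gives \eqref{eq:bound}.
For a Teichm\"uller curve, $\tau$ is the exponent of the finite group $\nu(L_\fo)$.
The integer $N(\cM)$ depends on $\theta$, and our results hold for every choice.

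\begin{example}\label{ex:origami}
Let $\cM$ be generated by a cover $f\colon X\to E$ of an elliptic curve, of degree $d$ and branched over one point.
Take $\theta=f^*f_*$.
Then $\chi=x(x-d)$, $\delta=d$, $\tau=1$ and $\cB=\{1,\dots,d\}$.
Since $d\ge2g-1$, the prime factors of $N(\cM)$ are the primes $p\le d$.
\end{example}

\begin{example}\label{ex:WD}
For a component of $W_D$ with $D$ nonsquare, let $\theta$ generate the quadratic order, with $\delta=\sqrt D$.
Here $q=1$, $L=0$ and $\tau=1$.
An element of $\fo$ has the form $\beta=(e+f\sqrt D)/2$ with $e\equiv fD\bmod2$, and the conjugates of $\beta/\delta$ are $(f\pm e/\sqrt D)/2$.
So $\cB$ consists of $\sqrt D$ and the elements with $f=1$ and $e^2<D$.
Hence $N(\cM)$ and $3N(D)$ have the same prime factors.
\end{example}

Two dimension counts will be used repeatedly.

\begin{lemma}\label{lem:ranks}
Let $\bF$ be a field which is an $\fo[1/\Delta]$-algebra.
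\begin{enumerate}
\item[(i)] Let $\theta$ be an endomorphism of an abelian variety $B/\bF$ with $\chi(\theta)=0$.
The dimension of $\Pi H^1_{\dR}(B)$ is the multiplicity of $\mu$ in the characteristic polynomial of $\theta$.
\item[(ii)] Let $G$ be a finitely generated $\fo$-module whose torsion has order invertible in $\bF$.
Then $\dim\Hom_\fo(G,\bF)$ is the rank of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
The characteristic polynomial of $\theta$ on $H^1_{\dR}$ is the image in $\bF[x]$ of the usual one, and $\lambda$ is a simple root of $\chi$ in $\bF$.
This gives (i).
The discriminant of $\mu$ divides $\Delta$, so $\fo[1/\Delta]$ is a Dedekind domain.
Finitely generated torsion-free modules over it are projective, which gives (ii).
\end{proof}

\section{Smoothness inside the stratum}\label{sec:smooth}

In this section we build a smooth model of $\bP\cM$, leaving open whether its special fiber is empty.

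\subsection{The derivative of a closed form}

Let $\bF$ be a field and $\bF[\epsilon]$ the ring of dual numbers.
Let $V$ be smooth over $\bF[\epsilon]$ with reduction $V_0$, and let $\alpha$ be a closed relative $1$-form on $V$.
The local trivializations $t$ of the deformation $V$ form a torsor under the tangent sheaf of $V_0$.
Write $\alpha=\alpha_0+\epsilon\dot\alpha_t$ in the trivialization $t$.
By Cartan's formula, changing $t$ by a vector field $\zeta$ changes $\dot\alpha_t$ by $d(\alpha_0(\zeta))$.

Pushing this torsor out along $\alpha_0$ gives an $\cO_{V_0}$-torsor $\cT(\alpha)$.
It has local sections $s_t$ and a flat connection, with
\[
s_{t+\zeta}=s_t+\alpha_0(\zeta),\qquad \nabla(s_t+f)=\dot\alpha_t+df .
\]
Its class $\dot\alpha\in H^1_{\dR}(V_0)$ is the Gauss--Manin derivative of $\alpha$.
A point $x\in V(\bF[\epsilon])$ with reduction $x_0$ determines an element $c(x)$ in the fiber of $\cT(\alpha)$ at $x_0$.
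Namely, $c(x)=s_t(x_0)$ for any $t$ in which $x$ is constant.
These constructions commute with pullback, and they are $\bF$-linear both in $\alpha$ and in the deformation.

\begin{lemma}\label{lem:deform}
Let $A$ be an abelian scheme over $\bF[\epsilon]$ with an endomorphism $\theta$ and an invariant form $\alpha$ such that $\theta^*\alpha=\lambda\alpha$, where $\lambda\in\bF$.
Let $Y$ be a smooth proper curve over $\bF[\epsilon]$, possibly disconnected, with a finite set $Q$ of disjoint sections.
Let $j\colon Y\to A$ be a map such that $\omega=j^*\alpha$ has divisor $\sum_{x\in Q}m_xx$.
Assume that $m_x!$ is invertible in $\bF$ for all $x\in Q$.
\begin{enumerate}
\item[(i)] The class $\dot\alpha$ lies in the $\lambda$-eigenspace of $H^1_{\dR}(A_0)$.
\item[(ii)] If $\dot\alpha=0$, there is a canonical homomorphism $\per\colon A(\bF[\epsilon])\to\bF$ with $\per\circ\,\theta=\lambda\per$.
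\item[(iii)] If moreover $\per(j(x))=0$ for all $x\in Q$, then the deformation $(Y,Q,\omega)$ is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from functoriality.

If $\dot\alpha=0$, then $\cT(\alpha)$ has a unique horizontal section $s$ with $s(0)=c(0)$.
Put $\per(x)=c(x)-s(x_0)$.
Let $m,p_1,p_2\colon A\times A\to A$ be the addition and the projections.
The identity $m^*\alpha=p_1^*\alpha+p_2^*\alpha$ makes $m^*s$ and $p_1^*s+p_2^*s$ sections of the same torsor on $A_0\times A_0$.
They differ by a constant and agree at the origin, so they are equal.
Hence $\per$ is additive.
In the same way $\theta^*s=\lambda s$, and this proves (ii).

In (iii), the horizontal section $j^*s$ of $\cT(\omega)$ takes the value $c(x)$ at each $x\in Q$.
Choose a local trivialization $t$ in which $Q$ is constant, and write $j^*s=s_t+f$.
Then $f(x)=0$, and $df=-\dot\omega_t$ vanishes to order at least $m_x$ at $x$.
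Since $m_x!$ is invertible, $f$ vanishes to order at least $m_x+1$.
Thus $f=\omega_0(\zeta)$ for a unique vector field $\zeta$, and $\zeta$ vanishes on $Q$.
Now $t+\zeta$ is the only trivialization whose associated section is $j^*s$.
These trivializations therefore glue, and they make $Q$ and $\omega$ constant.
\end{proof}

\subsection{The model}

Let $\cN$ be the stack over $\fo[1/\Delta]$ which classifies a point $(X,z_i,[\omega])$ of $\bP\cH$ together with an endomorphism $\theta$ of $\Jac X$ such that
\[
\chi(\theta)=0,\qquad\theta^*\omega=\lambda\omega,\qquad\nu(\cR)=0 .
\]
It is closed in the scheme of endomorphisms of the universal Jacobian.
So each of its connected components is finite and unramified over $\bP\cH$.
The multiplicity of $\mu$ in the characteristic polynomial of $\theta$ is locally constant, and we keep only the components where it equals $2r$.

\begin{proposition}\label{prop:tangent}
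At a geometric point where $(2g-2)!\,\tau$ is invertible, the tangent space to the fiber of $\cN$ has dimension at most $2r+\rho-1$.
\end{proposition}

\begin{proof}
Remember the form $\omega$ itself, which raises the dimension by one.
Apply Lemma~\ref{lem:deform} to a tangent vector, with $A=\Jac X$, $\alpha=\omega/\chi_1(\lambda)$ and $j(x)=q[x-z_1]$.
The class $\dot\alpha$ defines a linear map from the tangent space to $\Pi H^1_{\dR}$.
On its kernel, $\per\circ\,\nu$ defines a linear map to $\Hom_\fo(L_\fo/\cR,\bF)$.
The second map is injective, by part (iii) and the rigidity of endomorphisms.
By Lemma~\ref{lem:ranks}, the two targets have dimensions $2r$ and $\rho$.
\end{proof}

The endomorphism $\theta$ lifts the normalization of $\bP\cM$ to $\cN_\bC$.
The lift is a proper, generically injective immersion, and its source has dimension $2r+\rho-1$.
By Proposition~\ref{prop:tangent}, it is an isomorphism onto a connected component of $\cN_\bC$.
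In particular it is defined over $\Qb$.

From now on, fix a prime $p\nmid N(\cM)$ and an embedding of $\Qb$ in an algebraic closure of $W[1/p]$.
Since $\mu$ is separable modulo $p$, we have $\lambda\in W$.
Let $\cP\subseteq\cN_W$ be the reduced closure of the image of our component.
Its geometric generic fiber is the union of the conjugates of that component over $W[1/p]$.

\begin{corollary}\label{cor:smooth}
The stack $\cP$ is smooth over $W$, and it is finite and unramified over $\bP\cH_W$.
\end{corollary}

\begin{proof}
It is integral and flat over $W$, so its nonempty fibers have pure dimension $2r+\rho-1$.
They are smooth by Proposition~\ref{prop:tangent}.
The second assertion is inherited from $\cN$.
\end{proof}

\section{Boundary components of the special fiber}\label{sec:boundary}

We now compactify $\cP$ and study the components of the special fiber that miss it.

\subsection{Setup}

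Choose a prime $\ell\ne2,p$, and let $\cP_\ell$ be a connected component of the level $\ell$ cover of $\cP$.
Let $\bE$ be the Hodge bundle on the moduli stack of stable $n$-pointed curves, and let $\bP\bE$ be the bundle of lines in it.
Let $\cS$ be the normalization of $\bP\bE_W$ in the function field of $\cP_\ell$.
It is a projective scheme, flat over $W$ and finite over $\bP\bE_W$ (see \cite[2.24]{dJ}).
It carries a stable pointed curve $\cX$, and the open set over which $\cX$ is smooth is $\cP_\ell$.

Since $\cS$ is normal, $\theta$ extends to $\Pic^0(\cX/\cS)$ by \cite[I.2.7]{FC}.
So $\Pi\bE$ is a vector bundle of rank $r$ on $\cS$.
The tautological line bundle $\xi$ is a subbundle of it.

\begin{theorem}\label{thm:boundary}
Let $Z$ be an irreducible component of the special fiber of $\cS$.
Suppose that
\begin{equation}\label{eq:nonzero}
\xi^{2r-1}\cdot H^\rho\cdot Z\ne0
\end{equation}
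for some line bundle $H$.
Then $Z$ meets $\cP_\ell$.
\end{theorem}

The argument has three steps, which occupy the rest of the section.
Step 1 shows that direct summands of de Rham cohomology cut out by endomorphisms have no rational Chern classes on $Z$.
Step 2 combines this with \eqref{eq:nonzero}.
It shows that $q(J)$ has good reduction at $Z$, and that $q$ kills the Jacobians of the components on which $\omega$ vanishes.
Step 3 counts parameters and concludes that the curve over the generic point of $Z$ is smooth.

\subsection{Proof of Step 1}

Replace $Z$ by a finite normal cover, over whose function field the components and the branches at the nodes of the generic curve are defined.
Then $\cX|_Z$ is glued from stable pointed curves $\cY_v\to Z$ with smooth generic fibers $Y_v$.
Let $\Gamma$ be the dual graph and put $B=\prod_v\Jac Y_v$.
There is an exact sequence
\begin{equation}\label{eq:semiab}
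0\to T\to\Pic^0(\cX|_Z)\to\prod_v\Pic^0(\cY_v)\to0,
\end{equation}
where $T$ is the torus with character group $H_1(\Gamma,\bZ)$.
So $\theta$ acts on $T$ and on $B$.
On $B$ it is symmetric for the product polarization, because the Weil pairing of $B$ is induced by that of $J$ on a subquotient of the Tate module.

Let $\bH$ be the sum over $v$ of the first relative hypercohomology of the logarithmic de Rham complex $\cO_{\cY_v}\to\omega_{\cY_v/Z}$.
It is a vector bundle on $Z$ with generic fiber $H^1_{\dR}(B)$.
Let $\bE_B\subseteq\bH$ be its Hodge subbundle.
The use of Frobenius in the next proof follows Esnault and Viehweg \cite{EV}.

\begin{lemma}\label{lem:chern}
The action of $\End(B)$ on $H^1_{\dR}(B)$ extends to $\bH$.
For every idempotent $e\in\End(B)\otimes\Fp$, the rational Chern classes of $e\bH$ vanish in positive degrees.
\end{lemma}

\begin{proof}
Since $Z$ is normal, it suffices to extend the action over a discrete valuation ring.
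A homomorphism $\Jac Y_v\to\Jac Y_w$ comes from a line bundle on $Y_v\times Y_w$.
It acts on $H^1_{\dR}$ through the middle K\"unneth component of the first Chern class of that bundle.
The product $\cY_v\times\cY_w$ is log smooth, and the line bundle extends to a toroidal resolution of it.
Such a resolution does not change logarithmic de Rham cohomology, since it preserves logarithmic differentials and the derived direct image of its structure sheaf is the structure sheaf \cite[\S\S10--11]{Kato}.
So the K\"unneth component is integral.
The cup product on $\bH$ is perfect, so the action is integral too.

Let $\Fr$ be the absolute Frobenius of $Z$.
The logarithmic Cartier isomorphism gives the conjugate filtration
\[
0\to\Fr^*(\bH/\bE_B)\to\bH\to\Fr^*\bE_B\to0 .
\]
It is equivariant for $\End(B)$, as one sees at the generic point.
Let $e^{(p)}$ be obtained from $e$ by applying Frobenius to the coefficients.
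Then $[e^{(p)}\bH]=\Fr^*[e\bH]$ in the Grothendieck group of vector bundles.
If $e$ is defined over $\bF_{p^f}$, it follows that $[e\bH]=(\Fr^f)^*[e\bH]$.
Hence $c_i(e\bH)=p^{fi}c_i(e\bH)$.
\end{proof}

\subsection{Proof of Step 2}

Suppose that $\xi|_Z$ is a subbundle of a bundle $V$ of rank $b$ with trivial rational Chern classes.
Then $V\otimes\xi^{-1}$ has a nowhere vanishing section, so $c_1(\xi)^b=0$ rationally.
By \eqref{eq:nonzero}, \emph{every such $V$ has rank at least $2r$}.
We apply this twice.

\paragraph{The toric part.}
Let $t$ be the multiplicity of $\mu$ in the characteristic polynomial of $\theta$ on $H_1(\Gamma,\bZ)$.
Taking invariant differentials in \eqref{eq:semiab} gives
\[
0\to\Pi\bE_B\to\Pi\bE\to\cO_Z^{\,t}\to0 .
\]
So $\Pi\bE_B$ has rank $r-t$.
Since $\theta$ is symmetric, $\Pi\bH$ has rank $2(r-t)$.
Push the sequence out along $\Pi\bE_B\subseteq\Pi\bH$.
The resulting bundle has rank $2r-t$, contains $\xi$ as a subbundle, and has trivial rational Chern classes.
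Therefore $t=0$.

It follows that $q$ kills $T$, so the abelian variety $A=q(J)$ has good reduction at the generic point of $Z$.
Moreover $\xi\subseteq\Pi\bH$, and $\Pi\bH$ has rank $2r$.

\paragraph{Components where the form vanishes.}
Let $P\in\End(B)$ be the projector to the product of those $\Jac Y_v$ for which $\omega|_{Y_v}=0$.
We claim that
\begin{equation}\label{eq:qP}
qP=Pq=0 .
\end{equation}
The proof bounds $p$ by the positivity of the Rosati involution, as Goren and Lauter \cite{GL} did for curves with complex multiplication.

Let $\Tr$ denote the trace on the Tate module of $B$, extended linearly.
The characteristic polynomial of a symmetric endomorphism is a square, so $\Tr(\theta^iP)=\Tr(P\theta^iP)$ is even.
Thus
\[
\beta=\tfrac12\Tr\bigl(h(\theta)P\bigr)\in\fo .
\]
Suppose that $\Pi P\ne0$ in $\End(B)\otimes k$.
For each $\iota\colon k\to\bR$, the image $\Pi_\iota$ of $\Pi$ in $\End(B)\otimes\bR$ is a symmetric idempotent of trace $2r$.
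Writing $\dagger$ for the Rosati involution, we have
\[
2\,\iota(\beta/\delta)=\Tr(\Pi_\iota P)=\Tr\bigl((\Pi_\iota P)(\Pi_\iota P)^\dagger\bigr)>0 .
\]
The same formula with $1-P$ shows that $\Tr(\Pi_\iota P)\le2r$.
So $\beta\in\cB$, and $\beta$ is a unit in $W$.

Now view $\Pi P\Pi$ in $\End(B)\otimes\Fp$.
Its trace on $\bH$ is $2\beta/\delta\ne0$, so it does not act nilpotently.
It lies in a finite ring, so some positive power $e$ of it is an idempotent.
We have $0\ne e\bH\subseteq\Pi\bH$.
Also $e$ kills $\xi$, because $\Pi$ fixes $\omega$ and $P$ kills it.
Hence $\xi$ is a subbundle of $(\Pi-e)\bH$, which has rank less than $2r$.
By Lemma~\ref{lem:chern}, this is impossible.

So $\Pi P=0$.
Since $q=\sum_\iota\chi_1(\iota\lambda)\Pi_\iota$, we get $qP=0$.
Taking adjoints gives $Pq=0$.

\subsection{Proof of Step 3}

Complete the function field of $\cS$ at the generic point of $Z$, and let $\bK$ be the completed algebraic closure of the result.
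Denote its valuation by $v$.
Its residue field $\bF$ is an algebraic closure of $\Fp(Z)$.
We have a pointed curve $X$ over $\bK$, its stable reduction $X_0$, and an integral generator $\omega$ of $\xi$.
Put
\[
c=2g-1<p .
\]
This step is the only place where we need $p>2g-1$ rather than $p>2g-2$.

We will sort the components of $X_0$ into levels, as in \cite{BCGGM}, and count parameters level by level.
Over $\bC$, the linearity of each level is a theorem of Benirschke \cite{Ben}.
Here truncated $p$-adic logarithms take the place of periods.

\paragraph{Depth.}
View $\Gamma$ as the skeleton of the Berkovich curve $X^{\mathrm{an}}$.
Each $x\in\Gamma$ gives a valuation $v_x$ on functions.
It also gives one on forms, by comparison with a local generator of the relative dualizing sheaf.
On an annulus with coordinate $y$, this generator is $dy/y$.
We always have $v_x(df)\ge v_x(f)$.

Call $u(x)=v_x(\omega)$ the \emph{depth} of $x$.
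The minimum of $u$ is $0$.
The depth of a component of $X_0$, and of the marked points on it, is that of its vertex.
Since $\omega$ has no zeros on the annuli, $u$ is affine on each edge, with integer slope.
On a normalized component $Y$ of depth $s$, let $\eta_Y$ be the reduction of $\omega$ divided by a scalar of valuation $s$.
It has order $m_i$ at $z_i$, and order $b-1$ at a node where $u$ has outgoing slope $b$.
It has no other zeros or poles.
We call the node \emph{descending} if $b>0$.

Counting degrees gives two facts.
First, by stability, a component without descending nodes carries a marked point.
So from any component we can reach a marked point by descending.
Second, every slope satisfies $|b|\le c$.
To see this, take a generic $s>0$ and a connected component of $\{u\ge s\}$.
Suppose that the corresponding subcurve has arithmetic genus $g'$ and that $n'\ge1$ edges leave it.
Summing over these edges and over the marked points of the subcurve gives
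\[
\sum|b|=\sum m_i-(2g'-2)-n'\le2g-1 .
\]

\paragraph{The map to $A$.}
Let $j\colon X\to A$ be the map $x\mapsto q[x-z_1]$, and let $\alpha=\omega|_A/\chi_1(\lambda)$.
This is an integral invariant form with $j^*\alpha=\omega$ and $\theta^*\alpha=\lambda\alpha$.
Since $A$ has good reduction, $j$ extends to the stable model.
Indeed, over the local ring of $Z$ it extends to a desingularization \cite[\S8.4, Corollary 6]{BLR}, and it contracts the exceptional rational curves.

The natural map $A_0\to B$ has finite kernel, because the isogeny $q|_{A_0}$ factors through it.
Its composite with $j$ is, on each component of $X_0$, a translate of the Abel--Jacobi map followed by $q$.
So by \eqref{eq:qP}, the map $j$ contracts every component of positive depth.
On a component of depth zero, $\eta_Y$ is pulled back from $A_0$ and has no poles.
Hence no edge has both ends at depth zero.

\paragraph{Primitives.}
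Let $z$ be a marked point of positive depth.
Take the connected component containing $z$ of the union of all components of positive depth, and let $U_z\subset X^{\mathrm{an}}$ be its preimage under reduction.
For $0<s\le u(z)$, let $\Gamma_s(z)\subset U_z$ be the connected component of $\{u\ge s\}$ that contains the vertex of $z$.

\begin{lemma}\label{lem:osc}
Let $f\ne0$ be analytic on $U_z$, with $|f|\le1$ and $f(z)=0$.
Put
\[
o(s)=\min\{v_x(f):x\in\Gamma_s(z)\}.
\]
For each $s$ outside a discrete subset of $(0,u(z)]$, the minimum is attained at a point $x$ of depth $s$, interior to an edge, with the following property.
Near $x$, the function $f$ is dominated by a single monomial of degree $\pm a$ with $a\ge1$, and the left derivative of $o$ at $s$ is at least $a/c$.
In particular, $o(s)\ge s/c$ for all $s$.
\end{lemma}

\begin{proof}
The function $x\mapsto v_x(f)$ is piecewise affine with integer slopes.
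At each point, the sum of its outgoing slopes along $\Gamma$ is minus the number of zeros of $f$ retracting to that point.
Discard the depths of the vertices and of the break points.

Let $\Gamma'$ be a connected component of the subset of $\Gamma_s(z)$ where the minimum is attained.
The slopes in the directions leaving $\Gamma'$ have sum at most zero, and the directions that stay in $\Gamma_s(z)$ have positive slope.
If $\Gamma'\ne\Gamma_s(z)$, there is such a direction.
If $\Gamma'=\Gamma_s(z)$, the sum is negative because $f(z)=0$.
In both cases, some direction at a point $x\in\Gamma'$ leaves $\Gamma_s(z)$ with slope $-a\le-1$.
In that direction $u$ decreases at a rate between $1$ and $c$.
This gives the bound on the derivative.
Finally, $o$ is nonnegative, nondecreasing and piecewise affine, possibly with jumps.
So $o(s)\ge s/c$.
\end{proof}

The map $j-j(z)$ sends $U_z$ into the formal group of $A$, which is an open unit polydisc.
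By the lemma, its coordinates have valuation at least $s/c$ on $\Gamma_s(z)$.

On the formal group, $\alpha$ has a primitive which vanishes at the origin.
This primitive is additive, and $\theta$ multiplies it by $\lambda$.
Let $\Psi$ be the sum of its terms of degree less than $p$.
Then $\Psi$ has integral coefficients, and the coefficients of $\alpha-d\Psi$ vanish to order at least $p-1$.
Writing $\oplus$ for the group law, the integral power series
\begin{equation}\label{eq:additive}
\Psi(y\oplus y')-\Psi(y)-\Psi(y')\qquad\text{and}\qquad\Psi(\theta y)-\lambda\Psi(y)
\end{equation}
vanish to order at least $p$.
Put $\Phi_z=\Psi\circ(j-j(z))$.

\begin{lemma}\label{lem:primitive}
For $x\in\Gamma_s(z)$ we have $v_x(d\Phi_z-\omega)>s$ and $v_x(\Phi_z)\ge s$.
\end{lemma}

\begin{proof}
The first valuation is at least $ps/c>s$.
For the second, apply Lemma~\ref{lem:osc} to $f=\Phi_z$, and suppose that $o(s)<s$ for some $s$ outside the discrete set.
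At the point $x$ given by that lemma, $v_x(d\Phi_z)=s>v_x(\Phi_z)$.
This forces $p\mid a$.
So the left derivative of $o$ at $s$ is at least $p/c>1$.
Thus $o(s)-s$ is increasing wherever it is negative, and its jumps are upward.
Its lower limit at $s=0$ is nonnegative, so it is never negative.
\end{proof}

\paragraph{Distributing the relative periods.}
Let $s_1<\dots<s_I$ be the positive depths of components, and choose $\pi_i\in\bK$ of valuation $s_i$.
Let $L_i\subseteq L_\fo$ be generated by the differences $z'-z$ of marked points of depth at least $s_i$ with $\Gamma_{s_i}(z)=\Gamma_{s_i}(z')$.
Put $L_0=L_\fo$ and $L_{I+1}=0$.
Each $L_i$ is of the form $L_\sigma$.
Since $p\nmid\tau$, the modules
\[
G_i=(\cR+L_i)/(\cR+L_{i+1}),\qquad 0\le i\le I,
\]
have no $p$-torsion.
Their ranks $\rho_i$ add up to $\rho$.

\paragraph{Components of positive depth.}
Fix $i\ge1$.
The points of the formal group whose coordinates have valuation at least $s_i/c$ form an $\fo$-module.
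It contains $\nu(L_i)$, by the maximum principle.
By \eqref{eq:additive}, the function $\Psi$ is $\fo$-linear on this module, up to errors of valuation greater than $s_i$.
By Lemma~\ref{lem:primitive}, reducing $\pi_i^{-1}\Psi\circ\nu$ therefore gives an $\fo$-linear map
\[
w_i\colon L_i\to\bF,\qquad w_i(z'-z)=\overline{\Phi_z(z')/\pi_i}.
\]
It kills $\cR\cap L_i$.
It also kills $L_{i+1}$, by the same lemma at depth $s_{i+1}$.
So $w_i\in\Hom_\fo(G_i,\bF)$, which is a space of dimension $\rho_i$ defined over $\Fp$.

Let $Y$ be a component of depth $s_i$, and choose $z$ so that $\Gamma_{s_i}(z)$ contains its vertex.
Let $\varphi$ be the reduction of $\Phi_z/\pi_i$ on $Y$.
It is regular away from the nodes, and $d\varphi=\eta_Y$ if we use $\pi_i$ to normalize $\eta_Y$.
By Lemma~\ref{lem:primitive}, its order at a node of outgoing slope $b$ is at least $\min(b,0)$.
Compare this with the order $b-1$ of $d\varphi$.
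It follows that $b\ne0$, and that $\varphi$ has a pole of order exactly $|b|$ when $b<0$.

At a marked point $z'$ of $Y$ we have $\varphi(z')=w_i(z'-z)$.
At a descending node, let $z'$ be a marked point reached by descending through it.
By \eqref{eq:additive}, the function $\varphi-w_i(z'-z)$ is the reduction of $\Phi_{z'}/\pi_i$.
This reduction vanishes at the node, because $v_x(\Phi_{z'})\ge u(x)>s_i$ along the edge.
So the value of $\varphi$ there is again $w_i(z'-z)$.

The map $\varphi\colon Y\to\bP^1$ is separable, and it ramifies only at marked points and nodes.
The orders of $d\varphi$ show that all ramification indices are at most $c<p$, so $\varphi$ is tame.
If $w_i$ were zero, all marked points and nodes would lie over $0$ and $\infty$.
Then $\varphi$ would be a power map on $\bP^1$, and $Y$ would be unstable.
Hence $w_i\ne0$.

The ratios of the values of $w_i$ generate a field of transcendence degree at most $\rho_i-1$ over $\Fp$.
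Tame covers of $\bP^1$ with given branch points do not change under extension of algebraically closed fields \cite[XIII]{SGA1}.
So all components of depth $s_i$, with their marked points and nodes, are defined over the algebraic closure of this field.

\paragraph{Components of depth zero.}
Now let $Y$ be the disjoint union of the components of depth zero, and let $Q$ be its set of marked points and nodes.
We claim that the moduli of $(Y,Q,[\omega])$ have transcendence degree at most $2r+\rho_0-1$.

Multiply $\omega$ by a new indeterminate.
Lift the moduli point of $(Y,Q,\omega)$ to an \'etale chart of the relevant product of Hodge bundles, and let $\bF_1$ be the separable closure of its residue field.
We must show that $\bF_1$ has transcendence degree at most $2r+\rho_0$.

By \eqref{eq:qP}, the abelian variety $A'=q(B)$ lies in $\Jac Y$.
Abelian subvarieties and homomorphisms descend to a separably closed field of definition of the ambient varieties.
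So $A'$, the restriction of $\theta$ to it, and $q\colon\Jac Y\to A'$ are defined over $\bF_1$.
The same holds for the form $\alpha'=\omega|_{A'}/\chi_1(\lambda)$.

Let $j'\colon X_0\to A'$ be induced by $j$.
It vanishes at $z_1$ and is constant on components of positive depth.
On each component of $Y$ it satisfies $j'(x)-j'(x')=q[x-x']$.
Since $X_0$ is connected, the map $j'|_Y$ and the points $j'(z_1),\dots,j'(z_n)$ are defined over $\bF_1$.
These points satisfy the relations in $\cR+L_1$, and every point of $j'(Q)$ is one of them.

A derivation of $\bF_1$ over $\Fp$ gives a first-order deformation of all these data.
If the derivation is nonzero, then the deformation of $(Y,Q,\omega)$ is nontrivial.
By Lemma~\ref{lem:deform}, the space of derivations maps to $\Pi H^1_{\dR}(A')$, and the kernel embeds in $\Hom_\fo(G_0,\bF_1)$.
These spaces have dimensions $2r$ and $\rho_0$, by Lemma~\ref{lem:ranks}.
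The space of derivations has dimension equal to the transcendence degree, so the claim follows.

\paragraph{The count.}
The pointed curve $X_0$ and the line $[\omega]$ are obtained by gluing the pieces above.
Since $Z$ is finite over $\bP\bE$, we get
\[
2r+\rho-1=\dim Z\le(2r+\rho_0-1)+\sum_{i=1}^I(\rho_i-1)=2r+\rho-1-I .
\]
So $I=0$.
Every component has depth zero, and hence $\Gamma$ has no edges.
Thus $X_0$ is smooth, which proves Theorem~\ref{thm:boundary}.\qed

\section{Ramification and good reduction}\label{sec:conclusion}

We first produce a component to which Theorem~\ref{thm:boundary} applies, and deduce Theorem~\ref{thm:main}.
For Teichm\"uller curves, a comparison of degrees then rules out all other components.

\subsection{The general case}

Let $H$ be the pullback of a very ample line bundle on the coarse space of $\bP\bE$ over $\bZ$.

\begin{lemma}\label{lem:volume}
The degree of $\xi^{2r-1}H^\rho$ on the closure of $\bP\cM$ in $\bP\bE_\bC$ is nonzero.
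\end{lemma}

\begin{proof}
Let $\Theta$ be the Chern form of the area metric on $\xi$.
Costantini, M\"oller and Schwab \cite[Proposition 4.2]{CMS} proved that every power of $\Theta$ represents, as a current, the corresponding power of $c_1(\xi)$.
This takes place on a resolution of the closure of $\bP\cM$ in the multi-scale compactification, and that resolution maps to $\bP\bE$.
So the degree equals $\int_{\bP\cM}\Theta^{2r-1}\wedge\Omega^\rho$, where $\Omega$ is a Fubini--Study form for $H$.

Locally, the absolute periods give a holomorphic submersion from $\bP\cM$ to the space of positive lines in a Hermitian space of signature $(r,r)$.
Its fibers have dimension $\rho$.
The form $\Theta$ is pulled back from the nondegenerate $\mathrm U(r,r)$-invariant form on that space.
Hence $\Theta^{2r-1}$ is the pullback of a positive volume form, times a sign that depends only on $r$.
The form $\Omega$ is semipositive, and it is positive on a dense open set.
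So the integrand has constant sign and is not identically zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:volume}, the class $\xi^{2r-1}H^\rho$ has nonzero degree on the generic fiber of $\cS$.
By flatness, it has nonzero degree on some component of the special fiber.
By Theorem~\ref{thm:boundary}, the special fibers of $\cP_\ell$ and $\cP$ are nonempty.

Since $\cP_\ell$ is smooth, it has a $W$-point.
Its generic fiber is smooth and connected and has a rational point, so it is geometrically connected.
The same then holds for $\cP$.
Thus $\cM$ has no other conjugates over $W[1/p]$, which means that our embedding of $\Qb$ sends $K$ into $W[1/p]$.
The embedding was arbitrary, and (i) follows.

By Corollary~\ref{cor:smooth}, the stack $\cP$ is normal and finite over $\bP\cH_W$, and we now know that it is birational onto its image.
So it is the normalization of the closure of $\bP\cM$.
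Let $\mathfrak p$ be the prime of $K$ determined by the embedding.
The map $\cO_{K,\mathfrak p}\to W$ is faithfully flat and regular, so it commutes with closure and with normalization.
Smoothness, unramifiedness and nonemptiness of the fiber descend along it.
Passing to the $\bG_m$-torsor $\cH\to\bP\cH$ gives (ii).
\end{proof}

\subsection{Teichm\"uller curves}

Now let $r=1$ and $\rho=0$, so that $\cS$ is a relative curve and $\xi=\Pi\bE$.
We need a consequence of a theorem of Szpiro \cite{Szp}: in any characteristic, a non-isotrivial semistable family of curves of genus at least two over $\bP^1$, with smooth generic fiber, has at least three singular fibers.

\begin{lemma}\label{lem:szpiro}
A stable pointed curve over $\bP^1_{\Fp}$ whose topological type is constant over $\bG_m$ is a constant family.
\end{lemma}

\begin{proof}
The gluing maps between moduli stacks of stable curves are finite and unramified, and $\bP^1$ is simply connected.
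So the family is glued from families that are smooth over $\bG_m$, and we may treat each of them separately.

In genus zero, the cross-ratios map $\bG_m$ to $\bP^1\setminus\{0,1,\infty\}$, so they are constant.
In genus one, the $\ell$-torsion is tamely ramified and is trivialized by a cover $\bG_m\to\bG_m$.
The modular curve of level $\ell$ has at least three cusps, so the family is isotrivial.
In higher genus the underlying family is isotrivial by Szpiro's theorem.
An isotrivial stable family over $\bP^1$ is constant.
In positive genus, its sections are then constant as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Let $\Sigma\subset\cS$ be the closure of the cusps.
After a finite extension $W'$ of $W$, there is a stable modification $(\cS',\Sigma')\to(\cS,\Sigma)_{W'}$, by \cite[Theorem 1.5 and Corollary 1.3]{Tem}.
Here $\cS'$ is semistable, and $\Sigma'$ consists of disjoint sections in its smooth locus.
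The map is an isomorphism over $\cP_\ell$.
Call the nodes of the special fiber and its points on $\Sigma'$ \emph{special}.
Every smooth rational component contracted in $\cS_{W'}$ has at least three special points.

For a component $Z$ of the special fiber of $\cS'$, let $\gamma(Z)$ be the degree of the sheaf of forms on its normalization with simple poles at the special points.
M\"oller \cite{MoV} proved that on a Teichm\"uller curve the Kodaira--Spencer map identifies $\xi^{\otimes2}$ with the logarithmic canonical bundle, up to a twist of degree zero.
By flatness,
\begin{equation}\label{eq:sum}
\sum_Z\bigl(\gamma(Z)-2\deg\xi|_Z\bigr)=0 .
\end{equation}

The topological type of $\cX$ is constant on $Z$ away from the special points.
Indeed, a node over a nonspecial point has a local equation $xy=f$.
The divisor of $f$ passes through that point and lies in the union of $\Sigma'$ and the special fiber.
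So it contains $Z$, and the node persists along $Z$.

\emph{Suppose that $Z$ meets $\cP_\ell$.}
On the normalization of $Z$, the bundle $\Pi\bH$ has rank two and degree zero, by Lemma~\ref{lem:chern}.
The Gauss--Manin connection has logarithmic poles at the special points, and it induces a map
\[
\xi\to(\Pi\bH/\xi)\otimes\Omega^1(\log).
\]
This map is nonzero by the proof of Proposition~\ref{prop:tangent}, because $\rho=0$.
Hence $\gamma(Z)\ge2\deg\xi|_Z$.

\emph{Suppose that $Z$ does not meet $\cP_\ell$.}
Then $\deg\xi|_Z=0$, either because $Z$ is contracted or by Theorem~\ref{thm:boundary}.
We claim that $\gamma(Z)>0$.
The special fiber is connected and has a component of the first kind.
So if $\gamma(Z)\le0$, then $Z$ is a copy of $\bP^1$ with at most two special points, and it is not contracted.
By Lemma~\ref{lem:szpiro}, the family $\cX|_Z$ is constant.
Then $\theta$ and $\xi=\Pi\bE$ are constant too, which contradicts the finiteness of $\cS\to\bP\bE$.

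By \eqref{eq:sum}, there are no components of the second kind.
The locus where $\cX$ is singular has pure codimension one, so it is exactly $\Sigma'$.
Thus $\cS'$ is smooth along $\Sigma'$ and equals $(\cP_\ell)_{W'}$ elsewhere, so it is smooth over $W'$.
No component is contracted, so $\cS'\to\cS_{W'}$ is finite and birational.
The target is Cohen--Macaulay and regular in codimension one, hence normal, so this map is an isomorphism.
By flat descent, $\cS$ is smooth over $W$ and $\Sigma$ is \'etale over $W$.
This proves the statement with level structure.

The curve $\overline C$ is the quotient of the generic fiber of $\cS$ by a finite group, which changes the level structure and the labels.
This group acts on $\cS$.
The quotient of a smooth curve over $W$ by a finite group is smooth \cite[Notes on Chapters 8 and 10]{KaM}.
Distinct orbits of cusps have disjoint closures, so their images are disjoint sections.
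\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:WD}]
By Example~\ref{ex:WD}, it remains to treat $p=3$ when $3\nmid N(D)$.
Since $3>2g-2$, only Step 3 of Theorem~\ref{thm:boundary} needs a new argument.

Here $q=1$.
So Step 2 shows that $J$ has good reduction, and that $\omega$ is nonzero on each component of positive genus.
The unpointed stable reduction of $X$ is therefore either smooth or a union of two elliptic curves.
In the second case $\omega$ has no zero on the smooth locus, so $z_1$ specializes to the node.
Because $p$ is odd, the hyperelliptic involution acts near the node $xy=f$ by $(x,y)\mapsto(-x,-y)$.
It has no fixed point there on the generic fiber.
But $z_1$ is a Weierstrass point, which is a contradiction.
So the reduction is smooth, and the proof of Theorem~\ref{thm:curves} applies unchanged.
\end{proof}

\begin{thebibliography}{BCGGM}

\bibitem[BCGGM]{BCGGM} M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky, M.~M\"oller, \emph{Compactification of strata of Abelian differentials}, Duke Math. J. 167 (2018).

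\bibitem[Bec]{Bec} S.~Beckmann, \emph{Ramified primes in the field of moduli of branched coverings of curves}, J. Algebra 125 (1989).

\bibitem[Ben]{Ben} F.~Benirschke, \emph{The boundary of linear subvarieties}, J. Eur. Math. Soc. 25 (2023).

\bibitem[Bog]{Bog} G.~Bogo, \emph{Integrality of Picard--Fuchs differential equations of Kobayashi geodesics and applications}, arXiv:2512.09188.

\bibitem[BLR]{BLR} S.~Bosch, W.~L\"utkebohmert, M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[BM]{BM} I.~Bouw, M.~M\"oller, \emph{Differential equations associated with nonarithmetic Fuchsian groups}, J. Lond. Math. Soc. 81 (2010); arXiv:0710.5277.

\bibitem[Cal]{Cal} K.~Calta, \emph{Veech surfaces and complete periodicity in genus two}, J. Amer. Math. Soc. 17 (2004).

\bibitem[CMS]{CMS} M.~Costantini, M.~M\"oller, J.~Schwab, \emph{Chern classes of linear submanifolds with application to spaces of $k$-differentials and ball quotients}, arXiv:2303.17929.

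\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[EM]{EM} A.~Eskin, M.~Mirzakhani, \emph{Invariant and stationary measures for the $\mathrm{SL}(2,\bR)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).

\bibitem[EMM]{EMM} A.~Eskin, M.~Mirzakhani, A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\bR)$ action on moduli space}, Ann. of Math. 182 (2015).

\bibitem[EV]{EV} H.~Esnault, E.~Viehweg, \emph{Chern classes of Gauss--Manin bundles of weight 1 vanish}, $K$-Theory 26 (2002).

\bibitem[FC]{FC} G.~Faltings, C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Fi1]{FilS} S.~Filip, \emph{Semisimplicity and rigidity of the Kontsevich--Zorich cocycle}, Invent. Math. 205 (2016).

\bibitem[Fi2]{Fil} S.~Filip, \emph{Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math. 183 (2016); arXiv:1311.2350.

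\bibitem[Ful]{Ful} W.~Fulton, \emph{Hurwitz schemes and irreducibility of moduli of algebraic curves}, Ann. of Math. 90 (1969).

\bibitem[GL]{GL} E.~Goren, K.~Lauter, \emph{Class invariants for quartic CM fields}, Ann. Inst. Fourier 57 (2007).

\bibitem[Kat]{Kato} K.~Kato, \emph{Toric singularities}, Amer. J. Math. 116 (1994).

\bibitem[KaM]{KaM} N.~Katz, B.~Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton University Press, 1985.

\bibitem[KuM]{KuM} A.~Kumar, R.~Mukamel, \emph{Algebraic models and arithmetic geometry of Teichm\"uller curves in genus two}, Int. Math. Res. Not. (2017); arXiv:1406.7057.

\bibitem[McM]{McM} C.~McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. 16 (2003).

\bibitem[Mo1]{MoV} M.~M\"oller, \emph{Variations of Hodge structures of a Teichm\"uller curve}, J. Amer. Math. Soc. 19 (2006).

\bibitem[Mo2]{MoT} M.~M\"oller, \emph{Periodic points on Veech surfaces and the Mordell--Weil group over a Teichm\"uller curve}, Invent. Math. 165 (2006).

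\bibitem[Mo3]{MoL} M.~M\"oller, \emph{Linear manifolds in the moduli space of one-forms}, Duke Math. J. 144 (2008).

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Szp]{Szp} L.~Szpiro, \emph{Propri\'et\'es num\'eriques du faisceau dualisant relatif}, Ast\'erisque 86 (1981).

\bibitem[Tem]{Tem} M.~Temkin, \emph{Stable modification of relative curves}, J. Algebraic Geom. 19 (2010); arXiv:0707.3953.

\bibitem[Wri]{Wri} A.~Wright, \emph{The field of definition of affine invariant submanifolds of the moduli space of abelian differentials}, Geom. Topol. 18 (2014).

\end{thebibliography}

\end{document}
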